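\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{hypo}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tO}{\tilde O}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\Ex}{\mathbf{E}}

\title{Tight SETH Lower Bounds for Bicliques, Theta Graphs\\ and Generalized Sidon Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The pigeonhole principle finds a $4$-cycle in an $N$-vertex graph in $O(N^2)$ time, and a copy of $K_{s,t}$ in $O(N^s)$ time. It also tests whether $N$ integers form a Sidon set in nearly quadratic time. The tight lower bounds known for $4$-cycle enumeration and Sidon sets rested on the $3$SUM hypothesis, which has now been refuted. We show that, for large constant multiplicity, pigeonhole algorithms are optimal under the Strong Exponential Time Hypothesis (SETH).

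\begin{itemize}
\item For every $s\ge2$ and $\eps>0$ there is a constant $t$ such that detecting $K_{s,t}$ requires $N^{s-\eps}$ time. It is already this hard to distinguish $K_{s,t}$-free graphs from graphs containing $K_{s,N^\gamma}$, for some $\gamma>0$.
\item The same holds for the powers of every balanced rooted graph with $s$ roots. In particular, detecting $t$ internally disjoint paths of length $\ell$ between two vertices requires $m^{2\ell/(\ell+1)-\eps}$ time on $m$-edge graphs. This is the exponent of the fastest known algorithm for $2\ell$-cycles.
\item For every $h\ge2$ and $\eps>0$ there is a constant $g$ such that recognizing $B_h[g]$ sets requires $N^{h-\eps}$ time, even inside $[N^{h+\eps}]$. Both exponents are optimal.
\end{itemize}

All three follow from a tight lower bound for uncolored set intersection with a gap of constant versus polynomial. Its proof uses random linearized polynomials to make every tuple that repeats a color lose a polynomial factor. The $4$-cycle and Sidon problems themselves remain open.
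\end{abstract}

\section{Introduction}

To find a $4$-cycle in an $N$-vertex graph, list the paths of length two until some pair of endpoints appears twice. This takes $O(N^2)$ time, and Yuster and Zwick \cite{YZ97} conjectured that quadratic time is necessary. To test whether $N$ integers form a Sidon set, list the pairwise sums and look for a repetition. Both algorithms work for any multiplicity. The first detects the biclique $K_{s,t}$ in $O(N^s)$ time for all constants $s\ge2$ and $t$, by the counting argument of K\H{o}v\'ari, S\'os and Tur\'an \cite{KST54}. The second decides in $\tO(N^h)$ time whether a set is a \emph{$B_h[g]$ set}, meaning that no integer is a sum of $h$ of its elements in more than $g$ ways, up to order.

Lower bounds for these problems are hard to prove because the patterns are \emph{uncolored}. A reduction cannot prescribe which part of its instance plays which role, so it must avoid every accidental copy of the pattern. At the same time, the instance must be almost as dense as a pattern-free instance can be, or the algorithms above finish early.

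Abboud, Bringmann, Khoury and Zamir \cite{ABKZ22} introduced short cycle removal to deal with this difficulty. Jin and Xu \cite{JX23}, and independently Abboud, Bringmann and Fischer \cite{ABF23}, then removed additive structure from $3$SUM instances. Under the $3$SUM hypothesis they obtained the tight bounds $N^{2-o(1)}$ and $m^{4/3-o(1)}$ for $4$-cycle enumeration. Jin and Xu also obtained $N^{2-o(1)}$ for Sidon set verification.

The $3$SUM and APSP hypotheses are now known to be false \cite{AV26}. So is the hyperclique hypothesis \cite{Fis26,ALPPW26,CIMY26}, which supported the quadratic lower bound for induced $4$-cycles \cite{DV22}. These refutations do not affect SETH, which leads to our first question.

\begin{quote}\centering\em
Question 1: Does SETH imply that the pigeonhole algorithms are optimal?
\end{quote}

Jin and Xu also asked for lower bounds on $2\ell$-cycles that grow with $\ell$, as the $O(m^{2\ell/(\ell+1)})$ upper bound of Dahlgaard, Knudsen and St\"ockel \cite{DKS17} does. A further question of theirs is whether Sidon set verification stays hard in a range close to $N^2$; their reduction needs a range larger than $N^3$.

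\begin{quote}\centering\em
Question 2: Can a reduction reach the exponent $2\ell/(\ell+1)$, and the range $N^{2+\eps}$?
\end{quote}

We answer both questions affirmatively when the multiplicity is a large enough constant.

\subsection{Our Results}

Subgraphs need not be induced. All lower bounds hold against bounded-error randomized algorithms, under the randomized form of SETH.

\paragraph{Powers of rooted graphs.}
We use the terminology of Bukh and Conlon \cite{BC18}, extended from trees to graphs.

\begin{definition}\label{def:rooted}
A \emph{rooted graph of type $(s,a,b)$} is a graph $F$ with $b$ edges, an independent set of $s\ge2$ roots, and $a\ge1$ other vertices. We require that the non-roots induce a connected graph and that every root has a neighbor. We call $F$ \emph{balanced} if every set of $j$ non-roots is incident to at least $jb/a$ edges. The \emph{power} $F^t$ consists of $t$ copies of $F$ that share their roots and are otherwise disjoint.
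\end{definition}

Connectivity gives $b\ge a+s-1$, with equality exactly for trees. A star rooted at its $s$ leaves is balanced, and its power is $K_{s,t}$. A path of length $\ell\ge2$ rooted at its ends is balanced, and its power is the \emph{theta graph} $\Theta_{\ell,t}$. Thus $K_{2,2}=C_4$ and $\Theta_{\ell,2}=C_{2\ell}$.

\begin{theorem}[Main theorem]\label{thm:main}
Assume SETH. For every balanced rooted graph $F$ of type $(s,a,b)$ and every $\eps>0$, there are constants $t$ and $\gamma>0$ such that no $O(N^{s-\eps})$-time algorithm distinguishes the following cases for an $N$-vertex graph $G$ of maximum degree at most $N^{1-a/b}$:
\begin{itemize}
\item $G$ contains $F^{\lceil N^\gamma\rceil}$;
\item $G$ does not contain $F^t$.
\end{itemize}
\end{theorem}

The bound therefore applies to detecting $F^{t'}$ for every constant $t'\ge t$. For $s=2$, it needs only the Orthogonal Vectors conjecture. When $F$ is a tree, $O(N^s)$ time suffices on these graphs (Theorem~\ref{thm:upper}), so the exponent $s$ is optimal.

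\paragraph{Bicliques and theta graphs.}
Applying Theorem~\ref{thm:main} to stars and paths gives the following.

\begin{cor}\label{cor:graphs}
Assume SETH, and let $s,\ell\ge2$ and $\eps>0$. For every sufficiently large constant $t$:
\begin{enumerate}[(i)]
\item $K_{s,t}$ cannot be detected in $O(N^{s-\eps})$ time.
\item $\Theta_{\ell,t}$ cannot be detected in $O(N^{2-\eps})$ time, nor in $O((N+m)^{2\ell/(\ell+1)-\eps})$ time.
\end{enumerate}
\end{cor}

For the last bound, note that the hard graphs have $m\le N^{1+1/\ell}$. With $\ell=2$ we recover the exponents $2$ and $4/3$ of \cite{JX23,ABF23}, now for detecting $K_{2,t}$. In particular, a truly subquadratic algorithm for $4$-cycles could not extend to all $K_{2,t}$ with the same exponent, unless SETH fails.

\paragraph{Generalized Sidon sets.}
Sidon sets are the $B_2[1]$ sets. For larger multiplicity we obtain the optimal running time and the optimal range together.

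\begin{theorem}\label{thm:sidon}
Assume SETH. For every $h\ge2$ and $\eps>0$, there are constants $g$ and $\gamma>0$ such that no $O(N^{h-\eps})$-time algorithm distinguishes the following cases for a set $A\subseteq[N^{h+\eps}]$ with $|A|\le N$:
\begin{itemize}
\item some integer is a sum of $h$ elements of $A$ in at least $N^\gamma$ ways;
\item $A$ is a $B_h[g]$ set.
\end{itemize}
\end{theorem}

The range cannot be lowered to $[N^{h-\eps'}]$ with $\eps'>\eps$, since FFT counts all representations in time nearly linear in the range.

\paragraph{Uncolored set intersection.}
Both theorems come from one problem.

\begin{definition}[Gap Set Intersection]\label{def:gap}
An instance with parameters $(s,\delta,K,\gamma)$ consists of lists $U_1,\dots,U_s$, each of $n$ subsets of a universe $X$ with $|X|\le n^\delta$. The task is to distinguish:
\begin{itemize}
\item YES: there are $u_1\in U_1,\dots,u_s\in U_s$ with $|u_1\cap\dots\cap u_s|\ge n^\gamma$.
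\item NO: any $s$ distinct entries, \emph{whether or not they come from different lists}, have fewer than $K$ common elements.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:gap}
Assume SETH. For every $s\ge2$ and $\delta\in(0,1/2]$, there are constants $K$ and $\gamma>0$ such that Gap Set Intersection with parameters $(s,\delta,K,\gamma)$ has no $O(n^{s-\delta})$-time algorithm.
\end{theorem}

Lin \cite{Lin18} proved a constant-versus-polynomial gap for $s$-set intersection, with an $n^{\Omega(\sqrt s)}$ lower bound under ETH. Bukh, Karthik and Narayanan \cite{BKN21} proved the tight bound $n^{s-\eps}$ under SETH, for constant-factor approximation. Theorem~\ref{thm:gap} has Lin's type of gap and the tight exponent at once, over a small universe. The reduction to fixed patterns uses all three features.

\paragraph{What we do not prove.}
Our constants $t$ and $g$ depend on $\eps$. They are not explicit, because SETH does not say how large the clause width must be for a given $\eps$. We obtain no lower bound for $4$-cycles, $2\ell$-cycles or Sidon sets themselves, and we do not restore the distance oracle lower bounds of \cite{JX23,ABF23}.

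\subsection{Technical Overview}

Call a tuple \emph{rainbow} if it takes one entry from each list.

\paragraph{A gap among rainbow tuples.}
The distributed PCP method \cite{ARW17,Rub18,KLM19} turns Orthogonal Vectors into set intersection over a small universe. A solution has polynomially more common elements than a rainbow non-solution. Nothing is guaranteed for other tuples, and two similar vectors in one list may share almost all their elements.

\paragraph{Penalizing repeated colors.}
To correct this, we multiply each set by a second set that does not depend on the input. We want a given rainbow tuple to intersect polynomially more than \emph{every} non-rainbow tuple, with probability at least $n^{-\delta}$.

We start from the panchromatic graphs of \cite{BKN21}, which develop the Reed--Solomon construction of Karthik and Manurangsi \cite{KM20}. Each entry receives the zero set of a random polynomial whose leading part depends only on its color. If a color repeats, subtracting two polynomials lowers a degree, and so lowers the B\'ezout bound. With constant degrees, this gains a constant factor. A polynomial factor needs polynomially large degrees. But a random system of such degree is extremely unlikely to have all its solutions in the ground field.

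Our main new step is to use \emph{linearized} polynomials, whose monomials are Frobenius powers $x^{q^e}$. Cancelling the leading term then divides the degree by $q=n^{\Omega(1)}$. Moreover, the solutions form an $\F_q$-vector space of constant dimension, so it is enough for a basis to lie in the ground field. This happens with probability $q^{-O(1)}$, whatever the degree of that field over $\F_q$. In one variable, this abundance of split linearized polynomials was used for list decoding by Ben-Sasson, Kopparty and Radhakrishnan \cite{BKR10}.

\paragraph{From sets to graphs.}
Each set becomes a vertex. Each universe element becomes a large random graph attached to the sets that contain it. We choose its density so that it supplies a copy of $F$ on given roots with probability about $n^{-\gamma/2}$. A YES instance then has about $n^{\gamma/2}$ copies on the same roots. In a NO instance, every placement of the roots has $O(n^{-\gamma/2})$ copies in expectation, and a union bound excludes $F^t$ for a constant $t$. The polynomial gap is what lets an ordinary random graph work here, for all $F$ at once.

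\subsection{Further Related Works}

Passing from two copies to many has a precedent in extremal graph theory. The order of the Tur\'an number of $C_{2\ell}$ is a long-standing problem, while Conlon \cite{Con19} determined it for $\Theta_{\ell,t}$ with large $t$. Bukh and Conlon \cite{BC18} constructed $F^t$-free graphs with $\Omega(N^{2-a/b})$ edges for balanced rooted trees $F$. The degree bound in Theorem~\ref{thm:main} corresponds to this density. For very long even cycles, Lincoln and Vyas \cite{LV20} gave conditional lower bounds by reduction from directed cycle detection.

\subsection{Paper Organization}

Section~\ref{sec:prelim} states the hypothesis and the tools we cite. Section~\ref{sec:gap} proves Theorem~\ref{thm:gap}. Sections~\ref{sec:graphs} and~\ref{sec:sidon} derive Theorems~\ref{thm:main} and~\ref{thm:sidon}. Section~\ref{sec:upper} gives the matching algorithms, and Section~\ref{sec:open} lists open questions.

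\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,\lfloor n\rfloor\}$, and $\tO$ hides polylogarithmic factors. Asymptotic notation hides all parameters that do not depend on $n$, and $n$ is always sufficiently large. Sampling probabilities may be rounded to powers of two, which changes only constant factors below. An assumed algorithm is stopped when it exceeds its time bound, and is repeated $O(\log n)$ times to make its error at most $1/n$.

\subsection{Orthogonal Vectors}

Vectors $v_1,\dots,v_s\in\{0,1\}^d$ are \emph{orthogonal} if no coordinate is $1$ in all of them. The $s$-OV problem asks whether $s$ given lists of $n$ vectors contain an orthogonal rainbow tuple. We use SETH only through the following consequence \cite{IPZ01,Wil05}.

\begin{hypo}[$s$-OV hypothesis]\label{hyp:ov}
For every $\eps>0$ there is a constant $c$ such that $s$-OV in dimension $d=\lceil c\log_2 n\rceil$ has no randomized $O(n^{s-\eps})$-time algorithm.
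\end{hypo}

We need the protocol of Karthik, Laekhanukit and Manurangsi, which extends Rubinstein's protocol \cite{Rub18} to $s$ players.

\begin{theorem}[{\cite[Section 6]{KLM19}}]\label{thm:protocol}
For all integers $s\ge2$ and $\alpha\ge1$ there is a constant $\kappa$ and a protocol of the following form. Player $i$ holds $v_i\in\{0,1\}^d$, and a referee receives $d/\alpha$ bits of advice. Then $O(\log d)$ public coins are tossed, each player sends the referee $\kappa$ bits depending only on its vector and the coins, and the referee accepts or rejects. All computations take $\mathrm{poly}(d)$ time.
\begin{itemize}
\item If the vectors are orthogonal, some advice is accepted with probability $1$.
\item Otherwise, every advice is accepted with probability at most $1/2$.
\end{itemize}
\end{theorem}

\subsection{Algebraic Geometry}

\begin{lemma}[B\'ezout inequality \cite{Hei83}]\label{lem:bezout}
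Over an algebraically closed field, the common zero set of nonconstant polynomials $f_1,\dots,f_j$ has at most $\prod_i\deg f_i$ irreducible components.
\end{lemma}

We also use two basic facts about dimension. A polynomial that does not vanish identically on an irreducible variety cuts it in a set of smaller dimension. A nonempty common zero set of fewer than $s$ polynomials in $s$ variables is infinite.

\section{Reduction to Gap Set Intersection}\label{sec:gap}

\subsection{Overview}

Let $q$ be a prime, let $1\le r\le D$ be integers, and put $\F=\F_{q^D}$. For each color $i\in[s]$, define
\[
\caL_i=\Big\{\,x_i^{q^r}+\sum_{j=1}^s\sum_{e=0}^{r-1}c_{j,e}\,x_j^{q^e}\ :\ c_{j,e}\in\F\Big\}.
\]
Every such polynomial is an $\F_q$-linear map $\F^s\to\F$. Write $Z(L_1,\dots,L_j)$ for the set of common zeros in $\F^s$.

\begin{lemma}[Color separation]\label{lem:color}
Suppose $q\ge4s$.
\begin{enumerate}[(i)]
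\item If $L_i\in\caL_i$ for every $i\in[s]$, then $|Z(L_1,\dots,L_s)|\le q^{rs}$.
\item If the $L_i\in\caL_i$ are uniform and independent, then equality holds in (i) with probability at least $\frac12q^{-(rs)^2}$.
\item Let $i_1,\dots,i_s\in[s]$ contain a repetition, and let the $L_j\in\caL_{i_j}$ be uniform and independent. Then $|Z(L_1,\dots,L_s)|\le q^{rs-1}$ with probability at least $1-s\,q^{rs-Dr}$.
\end{enumerate}
\end{lemma}

The universe has size $q^{Ds}$, the failure probability in (iii) is about $q^{-Dr}$, and the probability in (ii) does not depend on $D$. This is why we will take $s\ll r\ll D$. We first deduce Theorem~\ref{thm:gap}, and then prove the lemma.

\subsection{The Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:gap} using Lemma~\ref{lem:color}]
Let $c$ be the constant of Hypothesis~\ref{hyp:ov} for $\eps=\delta/5$. Apply Theorem~\ref{thm:protocol} with $\alpha=\lceil2c/\delta\rceil$, and let $\kappa$ be its message length. There are $O(n^{\delta/2})$ advice strings. Define the constants
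\[
r=\Big\lceil\frac{4s(s+2)}{\delta}\Big\rceil,\quad D=sr^2,\quad
\beta=\frac{\delta}{4Ds(s\kappa+1)},\quad
K=\Big\lceil\frac{4(s+2)}{\beta}\Big\rceil,\quad \gamma=\frac\beta5 .
\]
Put $k=\lceil\beta\log_2n\rceil$ and $W=2^k$. Choose a prime $q\in[W^{s\kappa+1},2W^{s\kappa+1}]$ and construct $\F=\F_{q^D}$. These choices give
\begin{equation}\label{eq:params}
q^{(rs)^2}=q^{Ds}=\Theta(n^{\delta/4}),\qquad q^{Dr}=\Omega(n^{s+2}).
\end{equation}

Suppose that Gap Set Intersection with parameters $(s,\delta,K,\gamma)$ can be solved in $O(n^{s-\delta})$ time. Given an $s$-OV instance in dimension $\lceil c\log_2n\rceil$, we run $\lceil q^{(rs)^2}\ln n\rceil$ independent trials for each advice string. Each trial builds one instance in three steps.

\begin{enumerate}[(1)]
\item Sample $W$ independent sequences $\rho_1,\dots,\rho_W$, each containing the coins for $k$ independent runs of the protocol. Let $X_0$ consist of the tuples $(j,\sigma_1,\dots,\sigma_s)$, with $j\in[W]$ and $\sigma_i\in\{0,1\}^{\kappa k}$, such that the referee accepts all $k$ runs on coins $\rho_j$ and messages $\sigma_1,\dots,\sigma_s$. For a vector $v$ in list $i$, let $S_v\subseteq X_0$ consist of the tuples in which $\sigma_i$ is what player $i$ sends on input $v$ and coins $\rho_j$.
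\item For every entry $v$ of list $i$, independently choose a uniform $L_v\in\caL_i$. Put $T_v=S_v\times Z(L_v)\subseteq X_0\times\F^s$.
\item Form $X$ by keeping each element of $X_0\times\F^s$ independently with probability $W^{-3/4}q^{-rs}$. The list $U_i$ consists of the sets $T_v\cap X$ for the entries $v$ of list $i$.
\end{enumerate}

We have $|X_0|\le W^{s\kappa+1}\le q$, so $|X|\le q^{Ds+1}=O(n^{\delta/2})$, which is at most $n^\delta$. We report an orthogonal tuple if the assumed algorithm answers YES in some trial.

Observe that for a rainbow tuple, $|S_{v_1}\cap\dots\cap S_{v_s}|$ is exactly the number of $j$ for which all $k$ runs on coins $\rho_j$ accept.

\paragraph{Completeness.}
Fix an orthogonal rainbow tuple and an advice string that is always accepted for it. In a trial for this advice, the sets $S_v$ of the tuple have $W$ common elements. By Lemma~\ref{lem:color}(ii), its sets $T_v$ have $Wq^{rs}$ common elements with probability at least $\frac12q^{-(rs)^2}$. In that case $W^{1/4}$ of them survive step (3) in expectation. By the Chernoff bound, at least $W^{1/4}/2\ge n^\gamma$ survive with probability at least $1/2$. So some trial produces a YES instance with probability at least $1-n^{-1/4}$.

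\paragraph{Soundness.}
Suppose there is no orthogonal rainbow tuple, and consider one trial. We claim that, with probability $1-O(1/n)$,
\begin{equation}\label{eq:small}
|T_{v_1}\cap\dots\cap T_{v_s}|\le\sqrt W\,q^{rs}\qquad\text{for all distinct entries }v_1,\dots,v_s.
\end{equation}

For a rainbow tuple, each $\rho_j$ is accepted independently with probability at most $2^{-k}=1/W$. The probability of at least $\sqrt W$ acceptances is at most $1/\lceil\sqrt W\rceil!=n^{-\omega(1)}$. Together with Lemma~\ref{lem:color}(i), this gives \eqref{eq:small} for all rainbow tuples.

Any other tuple repeats a color. By Lemma~\ref{lem:color}(iii), its intersection has size at most $|X_0|\,q^{rs-1}\le q^{rs}$, except with probability $s\,q^{rs-Dr}$. By \eqref{eq:params}, this probability is $O(n^{\delta/4-s-2})$. There are at most $(sn)^s$ tuples, so the claim follows.

Given \eqref{eq:small}, the probability that a fixed tuple keeps at least $K$ common elements in step (3) is at most $(W^{-1/4})^K\le n^{-s-2}$. Hence the trial produces a NO instance with probability $1-O(1/n)$. There are $\tO(n^{3\delta/4})=o(n)$ trials, so all of them are NO instances with probability $1-o(1)$.

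\paragraph{Running time.}
Membership of one element in one set can be tested in polylogarithmic time, so a trial is built in $\tO(n^{1+\delta/2})$ time. The total time is
\[
\tO\big(n^{3\delta/4}\,(n^{1+\delta/2}+n^{s-\delta})\big)=\tO(n^{s-\delta/4}),
\]
because $s\ge2$ and $\delta\le1/2$. This contradicts the choice of $c$.
\end{proof}

\subsection{Random Linearized Polynomials}

\begin{proof}[Proof of Lemma~\ref{lem:color}]
(i) On $Z=Z(L_1,\dots,L_s)$, the monomial $x_i^{q^r}$ equals a polynomial of smaller total degree. Substituting repeatedly, every polynomial agrees on $Z$ with one whose degree in each variable is below $q^r$. Every function $Z\to\F$ is a polynomial. Comparing dimensions gives $|Z|\le q^{rs}$.

\medskip
(ii) For a tuple $Y=(y_1,\dots,y_{rs})$ of points of $\F^s$, let $M(Y)$ be the $rs\times rs$ matrix with entry $y_{k,j}^{q^e}$ in row $k$ and column $(j,e)$, where $j\in[s]$ and $0\le e<r$. Call $Y$ \emph{good} if $M(Y)$ is invertible.

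View $\det M(Y)$ as a polynomial in the coordinates $y_{k,j}$. It is nonzero, since different permutations contribute different monomials. Its degree is $s(1+q+\dots+q^{r-1})\le2sq^{r-1}\le|\F|/2$. By the Schwartz--Zippel lemma, at least half of the $|\F|^{rs^2}$ tuples $Y$ are good.

Let $Y$ be good. Requiring $L_i\in\caL_i$ to vanish on $Y$ is a linear system in its $rs$ coefficients, with matrix $M(Y)$. So exactly one system $(L_1,\dots,L_s)\in\caL_1\times\dots\times\caL_s$ vanishes on $Y$. Row $k$ of $M(Y)$ is an $\F_q$-linear function of $y_k$, so the points of $Y$ are linearly independent over $\F_q$. The system vanishes on their span, which has $q^{rs}$ points, and so it attains equality in (i).

By (i), one system vanishes on at most $(q^{rs})^{rs}$ tuples $Y$. Hence at least $\frac12|\F|^{rs^2}q^{-(rs)^2}$ systems attain equality. The total number of systems is $|\F|^{rs^2}$.

\medskip
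(iii) Let $V_j$ be the common zero set of $L_1,\dots,L_j$ over the algebraic closure of $\F$, with $V_0$ the whole space. We expose the polynomials one at a time. Suppose that $j<s$ and $\dim V_j\le s-j$. By Lemma~\ref{lem:bezout}, $V_j$ has at most $q^{rs}$ irreducible components.

Let $C$ be a component of positive dimension. Some coordinate $x_i$ takes infinitely many values on $C$. Fix all coefficients of $L_{j+1}$ other than $c_{i,0},\dots,c_{i,r-1}$. At most one choice of these $r$ coefficients makes $L_{j+1}$ vanish on $C$. Otherwise, subtracting two choices would give a nonzero polynomial in $x_i$ with infinitely many roots. Thus $L_{j+1}$ vanishes on $C$ with probability at most $q^{-Dr}$. If it vanishes on no component of positive dimension, then $\dim V_{j+1}\le s-j-1$.

It follows that $V_s$ is finite with probability at least $1-s\,q^{rs-Dr}$. Assume that it is, and take $j\ne j'$ with $i_j=i_{j'}$. Replacing $L_j$ by $L_j-L_{j'}$ does not change $V_s$. This difference is nonzero, since otherwise $V_s$ would be defined by $s-1$ equations and contain the origin, and so be infinite. The difference has no constant term, and its degree is at most $q^{r-1}$ because the leading terms cancel. Lemma~\ref{lem:bezout} now gives
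\[
|Z(L_1,\dots,L_s)|\le|V_s|\le q^{r-1}(q^r)^{s-1}=q^{rs-1}.\qedhere
\]
\end{proof}

\section{Applications to Subgraph Detection}\label{sec:graphs}

Fix a balanced rooted graph $F$ of type $(s,a,b)$, and recall that $b\ge a+1$. The following lemma converts the gap in set intersection into a gap between powers of $F$.

\begin{lemma}\label{lem:graph}
Let $0<\delta<1/(a+b)$, and let $K$ and $\gamma>0$ be constants. There is a constant $t$ and a randomized algorithm that maps a Gap Set Intersection instance with parameters $(s,\delta,K,\gamma)$ to a graph $G$ on $N=\Theta(n^{1+(a+b)\delta})$ vertices. It runs in $\tO(N^{2-a/b})$ time, and with probability $1-o(1)$:
\begin{enumerate}[(i)]
\item $G$ has maximum degree at most $N^{1-a/b}$;
\item if the instance is a NO instance, then $G$ does not contain $F^t$;
\item if the instance is a YES instance, then $G$ contains $F^{\lceil N^{\gamma/5}\rceil}$.
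\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} using Lemma~\ref{lem:graph}]
We may assume $\eps<1$. Choose $\delta$ small enough that both $N^{s-\eps}$ and $N^{2-a/b}$ are $O(n^{s-2\delta})$. This is possible because $2-a/b<s$. Take $K$ and $\gamma$ from Theorem~\ref{thm:gap}, and $t$ from Lemma~\ref{lem:graph}. An $O(N^{s-\eps})$-time algorithm that distinguishes cases (ii) and (iii) would solve Gap Set Intersection in $O(n^{s-\delta})$ time, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Put
\[
L=\lceil n^\delta\rceil,\qquad M=snL^a,\qquad N=(8L)^bM,\qquad
\lambda=n^{-\gamma/2},\qquad p=(\lambda/M^a)^{1/b}.
\]
Thus $M^ap^b=\lambda$ and $N\le n^2$.

Create a vertex, called a \emph{hub}, for each of the $sn$ entries of the lists. For each $x\in X$, create a set $V_x$ of $M$ new vertices. The \emph{potential edges} are the pairs inside one $V_x$, and the pairs joining $V_x$ to a hub whose set contains $x$. Include each potential edge independently with probability $p$. So far there are at most $2LM$ vertices. Add isolated vertices to reach $N$.

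\paragraph{Degrees and running time.}
Every expected degree is at most $2LM^{1-a/b}$. On the other hand,
\[
N^{1-a/b}=(8L)^{b-a}M^{1-a/b}\ge8LM^{1-a/b}.
\]
The Chernoff bound gives (i). The edges can be generated in time nearly linear in $N$ and their number, by sampling the gaps between consecutive included edges. We stop if a degree exceeds the bound.

\paragraph{Soundness.}
Fix any injective placement $\varphi$ of the roots among the vertices of $G$. A \emph{potential extension} of $\varphi$ is an injective map on $V(F)$ that extends $\varphi$ and sends every edge to a potential edge. It is \emph{present} if all these edges are in $G$, which has probability $p^b$. We count two kinds of potential extensions.

\begin{itemize}
\item \emph{No non-root is sent to a hub.} The non-roots induce a connected graph, so they all lie in a single $V_x$. Every root has a non-root neighbor, so its image lies in $V_x$ or is a hub whose set contains $x$. If all roots are placed on hubs, the NO condition leaves fewer than $K$ choices for $x$. Otherwise $\varphi$ determines $x$. There are at most $KM^a$ extensions of this kind.
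\item \emph{Some non-root is sent to a hub.} There are at most $a\cdot sn\cdot(2LM)^{a-1}\le a2^aM^a$ extensions of this kind.
\end{itemize}

The expected number of present extensions is therefore at most $C\lambda$, where $C=K+a2^a$.

A copy of $F^t$ rooted at $\varphi$ consists of $t$ present extensions whose non-roots are disjoint. Every edge of $F$ has a non-root endpoint, so these extensions use disjoint sets of edges and are present independently. Hence such a copy exists with probability at most $(C\lambda)^t$. Take $t=\lceil(4s+2)/\gamma\rceil$. A union bound over the at most $N^s\le n^{2s}$ placements shows that $G$ contains $F^t$ with probability $O(1/n)$.

\paragraph{Completeness.}
Let $u_1,\dots,u_s$ have at least $n^\gamma$ common elements, and place the roots on their hubs. For a common element $x$, let $Y_x$ count the present extensions whose non-roots all lie in $V_x$. Every injective map of the non-roots into $V_x$ is a potential extension, so $\Ex Y_x\ge\lambda/2$.

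Fix one such extension $\psi'$, and condition on its presence. Consider another, $\psi$, that sends exactly $j$ non-roots outside the image of $\psi'$, where $0\le j\le a$. There are $O(M^j)$ choices for $\psi$. Since $F$ is balanced, at least $jb/a$ edges are incident to these $j$ vertices, and $\psi'$ uses none of them. Therefore
\[
\Ex[Y_x\mid\psi'\text{ is present}]\le\sum_{j=0}^aO(M^j)\,p^{jb/a}=\sum_{j=0}^aO(\lambda^{j/a})=O(1).
\]
It follows that $\Ex Y_x^2=O(\Ex Y_x)$. By Cauchy--Schwarz,
\[
\Pr[Y_x>0]\ge\frac{(\Ex Y_x)^2}{\Ex Y_x^2}=\Omega(\lambda).
\]
Different elements $x$ involve disjoint sets of potential edges, so these events are independent. By the Chernoff bound, $\Omega(n^{\gamma/2})$ of them occur with probability $1-o(1)$. The resulting copies of $F$ share only their roots. Since $N^{\gamma/5}\le n^{2\gamma/5}$, this proves (iii).
\end{proof}

\section{Application to Generalized Sidon Sets}\label{sec:sidon}

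We use the classical power-sum construction of $B_h$ sets. For a prime $P>h$ and $z\in\F_P$, let $\nu_P(z)\in\{0,\dots,P-1\}^h$ be the vector $(z,z^2,\dots,z^h)$ reduced modulo $P$. By Newton's identities, a multiset of known size at most $h$ is determined by the sum of its vectors $\nu_P(z)$. Also, a nonzero difference $\nu_P(z)-\nu_P(z')$ determines $z$ and $z'$, because it gives $z-z'\ne0$ and $z^2-z'^2$ in $\F_P$.

\begin{proof}[Proof of Theorem~\ref{thm:sidon}]
We may assume $\eps\le1$. Apply Theorem~\ref{thm:gap} with $s=h$ and $\delta=\eps/(2h^2)$, obtaining $K$ and $\gamma$. Choose primes $P\in[hn,2hn]$ and $Q\in[n^\delta,2n^\delta]$. Name the $hn$ entries by distinct elements of $\F_P$, and the elements of $X$ by distinct elements of $\F_Q$.

Define tags $\tau_i(x)\in(\Z^h)^{h-1}$ as follows. For $i<h$, the tag has $\nu_Q(x)$ in block $i$ and zeros elsewhere. For $i=h$, it has $-\nu_Q(x)$ in every block. Let
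\[
A'=\big\{(\nu_P(u),\tau_i(x))\ :\ i\in[h],\ u\in U_i,\ x\in u\big\}.
\]
Different pairs $(u,x)$ give different vectors.

Consider a sum of $h$ elements of $A'$. Its first part determines the multiset of entries used. Let $X_i$ be the multiset of universe elements used with entries of $U_i$, and put $z_i=\sum_{x\in X_i}\nu_Q(x)$. The sizes $|X_i|$ are determined, and the second part of the sum equals $(z_1-z_h,\dots,z_{h-1}-z_h)$. There are three cases.

\begin{enumerate}[(1)]
\item The entries are not rainbow. Then some $X_i$ is empty, so $z_i=0$ and all the $z_j$ are determined. This determines all the $X_j$. There are at most $h!$ ways to match their elements to the entries.
\item The entries are rainbow and some $z_i-z_h$ is nonzero. This difference determines $X_h$, and then all the $X_j$. There is one representation.
\item The entries are rainbow and the second part is zero. The representations then correspond exactly to the common elements of the $h$ entries.
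\end{enumerate}

So a NO instance gives at most $g=\max\{K,h!\}$ representations of every sum, while a YES instance gives some sum with at least $n^\gamma$ representations.

It remains to pass to integers. Read each vector in mixed radix, with base $2hP$ for the first $h$ coordinates and base $2hQ$ for the others. This map is linear, and it is injective on sums of $h$ elements of $A'$. After a translation, we obtain a set $A$ of positive integers with the same representation counts. Its elements are at most $O(P^hQ^{h(h-1)})=O(n^{h+\eps/2})$.

Put $N=\lceil hn^{1+\delta}\rceil$. Then $|A|\le N$, $A\subseteq[N^{h+\eps}]$ and $n^\gamma\ge N^{\gamma/2}$. The set is built in $\tO(n^{1+\delta})$ time. Since $(h+2)\delta\le\eps$, we have $N^{h-\eps}=O(n^{h-2\delta})$. An $O(N^{h-\eps})$-time algorithm would thus contradict Theorem~\ref{thm:gap}.
\end{proof}

\section{Matching Algorithms}\label{sec:upper}

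For completeness we record the standard algorithms that match our lower bounds.

\begin{theorem}\label{thm:upper}
Let $s\ge2$ and $t$ be constants.
\begin{enumerate}[(i)]
\item $K_{s,t}$ can be detected in $O(N^s)$ time in any $N$-vertex graph.
\item If $F$ is a rooted tree of type $(s,a,b)$, then $F^t$ can be detected in randomized $O(N^s)$ time in graphs of maximum degree at most $N^{1-a/b}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Keep a counter for every set of $s$ vertices. For each vertex in turn, increment the counters of all $s$-subsets of its neighborhood, and stop when a counter reaches $t$. There are at most $tN^s$ increments.

(ii) We use color coding \cite{AYZ95}. Color the vertices at random with $at$ colors. Since $b=a+s-1$, all copies of $F$ can be enumerated in $O(N\cdot N^{(1-a/b)b})=O(N^s)$ time. For each placement of the roots, record which color sets appear on the non-roots of a copy. If $t$ of these sets are pairwise disjoint, the graph contains $F^t$. Conversely, the non-roots of a fixed copy of $F^t$ receive distinct colors with constant probability, so a constant number of repetitions suffices.
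\end{proof}

\section{Open Questions}\label{sec:open}

\begin{enumerate}
\item Does some hypothesis that survives \cite{AV26}, such as $4$SUM, imply that $4$-cycle detection or Sidon set verification needs $N^{2-o(1)}$ time? Our soundness analysis removes accidental copies by a union bound, which requires a large multiplicity.
\item Is there one constant $t$ for which $K_{2,t}$ needs $N^{2-o(1)}$ time? Is there an explicit $t$ for which SETH gives any superlinear bound in the number of edges?
\item Can the lower bounds of \cite{JX23,ABF23} for distance oracles with large constant stretch be based on SETH?
\end{enumerate}

\begin{thebibliography}{ALPPW26}
\small
\bibitem[ABF23]{ABF23} A. Abboud, K. Bringmann, N. Fischer. Stronger 3-SUM lower bounds for approximate distance oracles via additive combinatorics. STOC 2023.
\bibitem[ABKZ22]{ABKZ22} A. Abboud, K. Bringmann, S. Khoury, O. Zamir. Hardness of approximation in P via short cycle removal: cycle detection, distance oracles, and beyond. STOC 2022.
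\bibitem[ALPPW26]{ALPPW26} J. Alman, B. Li, N. Pant, K. Pratt, R. Williams. Finding hypercliques faster than brute force. arXiv:2611.05082.
\bibitem[ARW17]{ARW17} A. Abboud, A. Rubinstein, R. Williams. Distributed PCP theorems for hardness of approximation in P. FOCS 2017.
\bibitem[AV26]{AV26} J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
\bibitem[AYZ95]{AYZ95} N. Alon, R. Yuster, U. Zwick. Color-coding. J. ACM, 1995.
\bibitem[BC18]{BC18} B. Bukh, D. Conlon. Rational exponents in extremal graph theory. J. Eur. Math. Soc., 2018.
\bibitem[BKN21]{BKN21} B. Bukh, Karthik C. S., B. Narayanan. Applications of random algebraic constructions to hardness of approximation. FOCS 2021.
\bibitem[BKR10]{BKR10} E. Ben-Sasson, S. Kopparty, J. Radhakrishnan. Subspace polynomials and limits to list decoding of Reed--Solomon codes. IEEE Trans. Inf. Theory, 2010.
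\bibitem[CIMY26]{CIMY26} T. M. Chan, R. Itakura, Z. Ma, Y. Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813.
\bibitem[Con19]{Con19} D. Conlon. Graphs with few paths of prescribed length between any two vertices. Bull. London Math. Soc., 2019.
\bibitem[DKS17]{DKS17} S. Dahlgaard, M. B. T. Knudsen, M. St\"ockel. Finding even cycles faster via capped $k$-walks. STOC 2017.
\bibitem[DV22]{DV22} M. Dalirrooyfard, V. Vassilevska Williams. Induced cycles and paths are harder than you think. FOCS 2022.
\bibitem[Fis26]{Fis26} N. Fischer. The hyperclique hypothesis is false. arXiv:2611.03880.
\bibitem[Hei83]{Hei83} J. Heintz. Definability and fast quantifier elimination in algebraically closed fields. Theoret. Comput. Sci., 1983.
\bibitem[IPZ01]{IPZ01} R. Impagliazzo, R. Paturi, F. Zane. Which problems have strongly exponential complexity? J. Comput. Syst. Sci., 2001.
\bibitem[JX23]{JX23} C. Jin, Y. Xu. Removing additive structure in 3SUM-based reductions. STOC 2023.
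\bibitem[KLM19]{KLM19} Karthik C. S., B. Laekhanukit, P. Manurangsi. On the parameterized complexity of approximating dominating set. J. ACM, 2019.
\bibitem[KM20]{KM20} Karthik C. S., P. Manurangsi. On closest pair in Euclidean metric: monochromatic is as hard as bichromatic. Combinatorica, 2020.
\bibitem[KST54]{KST54} T. K\H{o}v\'ari, V. T. S\'os, P. Tur\'an. On a problem of K. Zarankiewicz. Colloq. Math., 1954.
\bibitem[Lin18]{Lin18} B. Lin. The parameterized complexity of the $k$-biclique problem. J. ACM, 2018.
\bibitem[LV20]{LV20} A. Lincoln, N. Vyas. Algorithms and lower bounds for cycles and walks: small space and sparse graphs. ITCS 2020.
\bibitem[Rub18]{Rub18} A. Rubinstein. Hardness of approximate nearest neighbor search. STOC 2018.
\bibitem[Wil05]{Wil05} R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. Theoret. Comput. Sci., 2005.
\bibitem[YZ97]{YZ97} R. Yuster, U. Zwick. Finding even cycles even faster. SIAM J. Discrete Math., 1997.
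\end{thebibliography}

\end{document}
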